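\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\df}{def}
\let\eps=\varepsilon
\let\sm=\setminus

\title{On the Tur\'an number of trees with linearly bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We sharpen the Erd\H os--S\'os theorem to an exact result for all trees with $k$ edges and maximum degree at most $ck$, where $c>0$ is an absolute constant. For every order of the host graph, some extremal graph is a disjoint union of complete graphs and complete bipartite graphs. As a corollary, every large tree of maximum degree at most $\sqrt k$ has the same Tur\'an number as the $k$-edge path, and $\sqrt k$ is best possible up to an additive constant.
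\end{abstract}

\section{Introduction}

Given a tree $T$ with $k$ edges, let $\ex(n,T)$ be the largest number of edges in a $T$-free graph on $n$ vertices. Erd\H os and S\'os (see~\cite{Erd}) conjectured that $\ex(n,T)\le (k-1)n/2$. If $n=qk+r$ with $0\le r<k$, then $q$ disjoint copies of $K_k$ and one copy of $K_r$ show that
\[
\ex(n,T)\ge f(n):=q\binom k2+\binom r2=\frac{(k-1)n-r(k-r)}2 .
\]
For paths, the conjecture is a theorem of Erd\H os and Gallai~\cite{EG}. Faudree and Schelp~\cite{FS} and Kopylov~\cite{Kop} later showed that for paths the exact value is $f(n)$.

Besomi, Pavez-Sign\'e and Stein~\cite{BPS} proved the conjecture for bounded degree trees in large dense host graphs. Pokrovskiy~\cite{Pok} removed the density assumption, while Reed and Stein~\cite{RS} removed the degree assumption, after approximate results in~\cite{Roz,DPRS}. In 2026 the AI model GPT-6 Astra found a short proof of the whole conjecture (see~\cite{RiS,Wood}). Riordan and Scott~\cite{RiS} added that, unless $T$ is a star, only disjoint unions of copies of $K_k$ attain the bound. So the bound is not attained when $k$ does not divide $n$, and it exceeds $f(n)$ by as much as $k^2/8$. As far as we know, the exact value has been found only for special trees, such as paths, stars, some trees of maximum degree close to $k$~\cite{SW,SWW} and some double stars~\cite{HL}.

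Our main result determines $\ex(n,T)$ for all $n$ and all trees whose maximum degree is at most a small linear function of $k$. Let $A$ and $B$ be the colour classes of $T$, of sizes $a\le b$. Call a graph \emph{basic} if each of its components is a complete graph on at most $k$ vertices, or a complete bipartite graph with at most $b-1$ vertices on each side. Basic graphs are $T$-free. Let $g(n)$ be the largest number of edges in a basic graph on $n$ vertices.

\begin{theorem}\label{thm:main}
There is $c>0$ such that every tree $T$ with $k$ edges and $\Delta(T)\le ck$ satisfies $\ex(n,T)=g(n)$ for all $n\in\mathbb N$.
\end{theorem}

The bipartite components matter precisely when $a(a+1)<k$ (see Fact~\ref{fact:g}). Since $a\ge k/\Delta(T)$, we obtain the following extension of the Faudree--Schelp theorem.

\begin{corollary}\label{cor:FS}
Let $T$ be a tree with $k$ edges and $\Delta(T)\le ck$. Then $\ex(n,T)=f(n)$ for all $n$ if and only if $a(a+1)\ge k$. In particular, this holds if $k\ge c^{-2}$ and $\Delta(T)\le\sqrt k$.
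\end{corollary}

Here $\sqrt k$ cannot be replaced by $\sqrt k+4$, as there are trees with $a=\lfloor\sqrt k\rfloor-1$ and maximum degree $\lceil k/a\rceil$. Theorem~\ref{thm:main} also needs a linear bound on the degree. It fails for every $c>2\sqrt2-2$, because an almost regular graph of degree $\lfloor ck\rfloor-1$ on $n=\lfloor\sqrt2k\rfloor$ vertices has more than $g(n)$ edges when $c<1$ and $k$ is large. We do not determine the best value of $c$.

To prove Theorem~\ref{thm:main} we study a smallest counterexample $G$. Exact embedding arguments show that $G$ contains no almost complete graph of order about $k$, and they exclude two bipartite structures as well. The next theorem then forces $G$ to be dense, and we finish with the regularity method. For trees of bounded degree, stability results were obtained by Pokrovskiy~\cite{Pok}.

\begin{theorem}\label{thm:stab}
For every $\xi>0$ there is $c>0$ such that the following holds for each tree $T$ with $k$ edges and $\Delta(T)\le ck$. Every $T$-free graph of average degree at least $(1-c)k$ has a subgraph that arises from $K_k$, $K_{k,k}$ or $K_{\lfloor k/2\rfloor,2k}$ by deleting at most $\xi k$ vertices and at most $\xi k^2$ edges.
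\end{theorem}

There is also a consequence for the $\ell$-colour Ramsey number $r_\ell(T)$, for which the Erd\H os--S\'os theorem gives the bound $\ell(k-1)+2$. If $\ell\ge2$ and $n=\ell k-t$ with $0<t<k$, then $\ell f(n)<\binom n2$ is equivalent to $t(t+1)<\ell k$. Applying Corollary~\ref{cor:FS} to the largest colour class gives the following.

\begin{corollary}
If $k\ge c^{-2}$ and $2\le\ell\le k$, then every tree $T$ with $k$ edges and $\Delta(T)\le\sqrt k$ satisfies $r_\ell(T)\le\ell k-\lfloor\sqrt{\ell k}\rfloor+1$.
\end{corollary}

Section~\ref{sec:prelim} collects our tools. Theorem~\ref{thm:stab} is proved in Section~\ref{sec:stab}, and Theorem~\ref{thm:main} in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $|H|$, $e(H)$, $\delta(H)$ and $d(H)$ for the order, size, minimum degree and average degree of a graph $H$, and set $\df(H)=(k-1)|H|-2e(H)$. For $U\subseteq V(H)$, let $e^+(U)$ be the number of edges with at least one end in $U$, and let $N(U)=\bigcup_{u\in U}N(u)$. The \emph{$d$-core} of $H$ is what remains after repeatedly deleting vertices of degree less than $d$. If no subgraph of $H$ has larger average degree than $H$, then $e^+(U)\ge d(H)|U|/2$ for all $U$.

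Both theorems are proved by contradiction. We therefore fix a sequence of trees $T$ with
\[\Delta:=\Delta(T)=o(k),\]
and all asymptotic notation refers to this sequence. We pass to subsequences without comment, so that every ratio we consider converges in $[-\infty,\infty]$. A statement proved for every fixed $\gamma>0$ also holds when $\gamma\to0$ sufficiently slowly. Estimates that concern all vertices of a set are uniform, and we omit rounding where it is irrelevant. We put $\alpha=a/(k+1)$ and $\beta=b/(k+1)$.

\subsection{Trees and basic graphs}

The \emph{branches} at a vertex $z$ of $T$ are the components of $T-z$. A \emph{pendant subtree} $(T^*,z)$ consists of $z$ and some of its branches. The following facts are standard; see~\cite{BPS,Kri}.

\begin{lemma}\label{lem:trees}
\begin{enumerate}[(i)]
\item For each integer $1\le s\le k$, there is a pendant subtree with between $s$ and $2s$ edges.
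\item $T$ has a \emph{centroid}, a vertex whose branches have at most $(k+1)/2$ vertices each.
\item For fixed $\sigma>0$, either colour class of $T$ contains a set of $o(k)$ vertices, called \emph{seeds}, whose removal leaves components of order at most $\sigma k$.
\item For $\ell>2$, every tree on $s\ge2$ vertices has at least $s/4\ell$ leaves or at least $s/4\ell$ disjoint \emph{bare paths} of length $\ell$, that is, paths whose inner vertices have degree $2$.
\end{enumerate}
\end{lemma}

For (iii), take $O(1/\sigma)$ separating vertices and replace those in the wrong class by their neighbours. The next fact holds for every tree.

\begin{fact}\label{fact:g}
The function $g$ is superadditive, and $f(n)\le g(n)\le f(n)+n$. Moreover, $g=f$ if and only if $a(a+1)\ge k$.
\end{fact}

\begin{proof}
Clearly $f$ and $g$ are superadditive and $f\le g$. A component on $\nu\le k$ vertices has at most $f(\nu)$ edges. For $k\le\nu\le 2(b-1)=2(k-a)$, the difference $f(\nu)-\lfloor\nu^2/4\rfloor$ decreases with $\nu$, and at $\nu=2(k-a)$ it equals $a(a+1)-k$. The remaining claims follow.
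\end{proof}

\subsection{A counting lemma}

We need a refinement of the proof of the Erd\H os--S\'os theorem. The two injections below are those of that proof~\cite{RiS,Wood}. Attwa~\cite{Att} observed that the proof also bounds the number of vertices of degree at least $k$, by saving one leaf. We save many edges of $T$ at once.

Root $T$ at a leaf, and let $c(y)$ be the number of children of $y$. Let $\mathcal E$ be a set of edges of $T$ not containing the edge at the root, and let $L\subseteq V(H)$. A \emph{weak copy} of a subtree $R\subseteq T$ is an embedding into $H$ of a subtree $R'\subseteq R$ containing the top vertex of $R$, such that every edge of $R$ leaving $R'$ lies in $\mathcal E$ and has its upper end embedded in $L$.

\begin{lemma}\label{lem:count}
If $H$ contains no weak copy of $T$, then, with $y$ denoting the lower end of $xy$,
\[
\sum_{xy\in\mathcal E}\Big(|L|+\sum_{u\in N(L)\sm L}\deg(u,L)\min\Big\{1,\frac{c(y)}{\deg(u)}\Big\}\Big)\le\df(H).
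\]
\end{lemma}

The case $\mathcal E=\emptyset$ is the Erd\H os--S\'os theorem.

\begin{proof}
Let $n=|H|$. Consider the pairs $(\pi,i)$, where $\pi=(v_0,\dots,v_{n-1})$ is an ordering of $V(H)$ and $v_0v_i\in E(H)$. Call such a pair \emph{$R$-bad} if $\{v_0,\dots,v_{i-1}\}$ contains no weak copy of $R$ with top vertex $v_0$. Let $\Phi(R)$ be the number of $R$-bad pairs divided by $(n-1)!$. Then $\Phi(T)=2e(H)$, and $\Phi$ vanishes on single vertices.

Suppose $R$ is the union of $R_1$ and $R_2$, which share only their top vertex. Given a pair that is $R$-bad but not $R_1$-bad, take the least $j$ such that $\{v_0,\dots,v_j\}$ contains a weak copy of $R_1$ at $v_0$. Move $v_1,\dots,v_j$ to just after $v_i$. Together with the index $i-j$, this gives an $R_2$-bad pair. The map is injective, since $j$ can be recovered from its minimality. Hence $\Phi(R)\le\Phi(R_1)+\Phi(R_2)$.

Now let $R$ consist of $y$ and all its descendants, and let $R^+$ arise by adding the parent $x$ of $y$. Call an $R^+$-bad pair \emph{exceptional} if $\{v_0,\dots,v_i\}$ contains a weak copy of $R^+$ at $v_0$. Each $\pi$ has at most one exceptional pair, and swapping $v_0$ with $v_i$ maps the other $R^+$-bad pairs injectively to $R$-bad pairs. So $\Phi(R^+)\le\Phi(R)+n$. If $R^+=T$, there are no exceptional pairs and the term $n$ can be dropped.

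If $xy\in\mathcal E$, then all $R^+$-bad pairs have $v_0\notin L$. So $n$ can be replaced by $n-|L|$, and the image of the swap contains no pair with $v_i\in L$. In particular, it misses the pairs in which $v_0\notin L$, and $v_i\in L$ is among the first $c(y)$ neighbours of $v_0$. These pairs are $R$-bad, and their number is $(n-1)!$ times the inner sum in the lemma. Summing over the edges of $T$ finishes the proof.
\end{proof}

\subsection{Regularity Lemma}

We use the degree form of Szemer\'edi's regularity lemma (see~\cite{KS}). For all $\eps>0$ there is $M_0$ such that for all $\eta\in[0,1]$, every large graph $H$ has a subgraph $H'$ with the following properties. It misses at most $\eps|H|$ vertices, each of its vertices loses at most $(\eta+2\eps)|H|$ neighbours, and $V(H')$ splits into at most $M_0$ independent \emph{clusters} of equal size, any two of which form an $\eps$-regular pair of density $0$ or at least $\eta$. Clusters are \emph{adjacent} in the latter case. If $C,D$ are adjacent and $Y\subseteq D$ has more than $\eps|D|$ vertices, then all but $\eps|C|$ vertices of $C$ are \emph{typical} to $Y$, meaning that they have at least $(\eta-\eps)|Y|$ neighbours there.

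The next lemma is our only use of regularity. Its embedding strategy follows~\cite{BPS,Roz}, and weightings of the kind used in its proof are studied in~\cite{DPRS}.

\begin{lemma}\label{lem:cover}
Let $H$ be a $T$-free graph on $\Theta(k)$ vertices. There are $k'=(1+o(1))k$ and a graph $H^*$ on all but $o(k)$ vertices of $H$, in which each vertex is adjacent to all but $o(k)$ of its neighbours from $H$, such that every neighbourhood $N=N(x)$ satisfies the following in $H^*$.
\begin{enumerate}[(i)]
\item There is an independent set $P\subseteq N$ with $|N\sm(P\cup N(P))|+|N(P)|/\alpha\le k'$.
\item There is a partition $V(H^*)=I\cup R\cup S$ such that every edge that meets both $N$ and $I$ also meets $S$, and $|R|+|S\cap N|/\alpha+|S\sm N|/\beta\le k'$.
\item If $a=o(k)$, then $|N(N)|\le k'$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to prove this for a small fixed $\xi>0$, with $k'=(1+\xi)k$ and error terms $\xi k$. Apply the regularity lemma with constants $\eps\ll\eta\ll\xi,k/|H|$, and let $m$ be the size of the clusters. Obtain $H^*$ by joining adjacent clusters completely. Let $X$ be the cluster of $x$. An \emph{arc} is a pair $(C,D)$ of adjacent clusters with $C$ adjacent to $X$.

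Let $(\alpha_1,\alpha_2)$ be $(\alpha,\beta)$ or $(\beta,\alpha)$. We claim that there is $y:V(H^*)\to[0,\infty)$, constant on clusters, with
\begin{equation}\label{eq:cover}
\textstyle\sum_vy(v)\le k'\qquad\text{and}\qquad\alpha_1y(C)+\alpha_2y(D)\ge1\ \text{ for every arc }(C,D).
\end{equation}
Otherwise, linear programming duality gives weights $w(C,D)\ge0$ on the arcs, of total more than $k'$, such that $\alpha_1\sum_Dw(C,D)+\alpha_2\sum_Dw(D,C)\le m$ for every cluster $C$. We use them to embed $T$ into $H$.

Let $A_i$ be the colour class of size $\alpha_i(k+1)$. Choose seeds in $A_2$ with $\sigma\ll\eps m/k$, and root $T$ at a seed. Reserve a set $X'\subseteq X$ of size $\xi m/10$ for the seeds, and call the unused vertices outside $X'$ \emph{free}. We proceed as long as every cluster has $\xi m/4$ free vertices, always embedding $A_1$ into vertices typical to $X'$.

All but $\sqrt\eps m$ vertices of $X$ are typical to the free part of $C$ for a set of arcs $(C,D)$ carrying a $(1-\sqrt\eps)$-fraction of the weight. So we can embed the next seed into such a vertex $v\in X'$. In each of these clusters $C$, temporarily set aside $3\eps m$ free neighbours of $v$. For each component hanging from the seed in turn, choose one of these arcs $(C,D)$ at random, proportionally to its weight. Embed the root of the component into a vertex set aside in $C$. Embed its other vertices into free vertices that are not set aside, with $A_1$ going to $C$ and $A_2$ to $D$. This is possible if we always use vertices typical to the available part of the opposite cluster.

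For a given cluster, the conditional expectations of the numbers of vertices it receives sum to at most $(k+1)m/((1-\sqrt\eps)k')\le(1-0.9\xi)m$. The conditional variances sum to at most $\sigma km$. By Chebyshev's inequality, with positive probability no cluster receives more than $(1-\xi/2)m$ vertices, and then all of $T$ is embedded. This proves~\eqref{eq:cover}.

Now choose $\tau\in(0,1)$ uniformly at random. For every $\lambda>0$ and every vertex $v$,
\[\Pr\big(y(v)>1-\tau\big)+\lambda\Pr\big(y(v)\ge1+\lambda\tau\big)\le y(v).\]
For (i), take $\alpha_1=\beta$ and $P=\{v\in N:y(v)\le1-\tau\}$. Then $y\ge1+\tau\beta/\alpha$ on $N(P)$. For (ii), take $\alpha_1=\alpha$ and $I=\{v:y(v)\le1-\tau\}$. Let $S$ consist of all $v\in N$ with $y(v)\ge1+\tau\beta/\alpha$ and all $v\notin N$ with $y(v)\ge1+\tau\alpha/\beta$. The condition on the edges follows from~\eqref{eq:cover}. In both cases the expression to be bounded has expectation at most $\sum_vy(v)\le k'$.

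Finally, if $a=o(k)$, then $S\cap N$ is a union of clusters of size at most $\alpha k'<m$, and thus empty. So $N(N)\subseteq R\cup S$, which gives (iii).
\end{proof}

Call a vertex of $H^*$ \emph{heavy} if its degree exceeds $k'$, and \emph{light} if its degree is at most $k'/2$. For heavy $x$, let $P_x$ be given by (i) and put $S_x=N(P_x)$. Then
\begin{equation}\label{eq:heavy}
|P_x|\ge\deg(x)-k'+|S_x|\qquad\text{and}\qquad\delta(H^*)\le|S_x|\le\alpha k'\le k'/2,
\end{equation}
and all vertices of $P_x$ are light. Give each vertex $v$ the charge $k'-\deg(v)$, and let each light vertex pass one unit to each heavy neighbour. The resulting charges $\chi$ satisfy
\begin{equation}\label{eq:charge}
\textstyle\sum_v\chi(v)=\sum_v(k'-\deg(v)),\qquad\chi\ge0,\qquad\chi(x)\ge|S_x|\ \text{ for heavy }x.
\end{equation}

\section{Host graphs of average degree close to $k$}\label{sec:stab}

A \emph{block} is a pair $(P,Q)$ of vertex sets such that each vertex of either set is adjacent to all but $o(k)$ vertices of the other, and which has one of the following types.
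\begin{enumerate}[(I)]
\item $P=Q$ and $|Q|=(1+o(1))k$.
\item $P\cap Q=\emptyset$, both sets have size $(1+o(1))k$, and $a=o(k)$.
\item $P\cap Q=\emptyset$, both $|Q|$ and $a$ are $(\frac12+o(1))k$, and $(1-o(1))k\le|P|\le2k$.
\end{enumerate}
If only $o(k^2)$ edges are missing between two sets of size $\Theta(k)$, then deleting $o(k)$ vertices gives the adjacency condition. Theorem~\ref{thm:stab} follows from the next statement.

\begin{proposition}\label{prop:stab}
Every $T$-free graph $H$ with $d(H)\ge(1-o(1))k$ contains a block of type I or II, or a block of type III with $|P|=2k$.
\end{proposition}

\subsection{Almost regular graphs}

\begin{lemma}\label{lem:regular}
Every $T$-free graph $H$ with $d(H)\ge(1-o(1))k$ and $\Delta(H)\le(1+o(1))k$ contains a block of type I or II.
\end{lemma}

\begin{proof}
Passing to a densest subgraph, we may assume that $e^+(U)\ge(\frac12-o(1))k|U|$ for all $U$. For $\gamma>0$, let $W(y)$ be the set of all $u$ with $|N(u)\triangle N(y)|\le\gamma k$.

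Suppose that for some $\gamma\to0$ there is $y$ with $\deg(y),|W(y)|\ge(1-\gamma)k$. We obtain sets $P\subseteq W(y)$ and $Q\subseteq N(y)$ of size $(1+o(1))k$ satisfying the adjacency condition. If they share a vertex, then $|P\triangle Q|=o(k)$ by the degree bound, and $P\cap Q$ gives a block of type I. Otherwise $T$ embeds greedily unless $a=o(k)$, and we have type II. So we may fix $\gamma>0$ such that $|W(y)|<(1-\gamma)k$ whenever $\deg(y)\ge(1-\gamma)k$. We will embed $T$.

Take a pendant subtree $(T^*,z)$ with $\theta k$ edges, where $\theta\to0$ sufficiently slowly. Put $\xi=\theta^{1/4}$ and $p=(1-\xi)\theta$. Let $V_0$ be the set of vertices of degree at least $(1-\theta^2)k$, and let $V_{i+1}$ be the set of vertices with at least $(1-\theta^2)k$ neighbours in $V_i$. Only $o(\theta^2|H|)$ vertices lie outside $V_2$. By the Chernoff bound and the local lemma, there is a set $R$ with $|R\cap X|=p|X|\pm\theta^2k$ for every set $X$ of the form $N(x)\cap V_1$, $N(x)\cap N(y)$, or $N(x)\cap W(y)$ with $y\in V_0$. (Each vertex lies in only polynomially many of these sets.)

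The graph $H[V_2\sm R]$ has average degree at least $(1-p-O(\theta^2))k>(1-\theta)k$. By the Erd\H os--S\'os theorem it contains $T-(T^*-z)$. Let $F$ be the vertex set of this copy, and $v$ the image of $z$. Let $K$ be the $2\theta k$-core of $H-F$, and let $Y$ be the set of vertices outside $F$ and $K$. We may assume that $v$ has fewer than $\Delta$ neighbours in $K$, or else we finish greedily.

At most $2\theta k|Y|$ edges of $H-F$ meet $Y$, and $e(Y,F)\le(1+o(1))k^2$. Hence $|Y|\le3k$, and all but $o(k)$ vertices of $Y$ have at most $\sqrt\theta k$ neighbours outside $F$. Let $Y_1$ consist of those that also lie in $V_0$. Their neighbourhoods differ from $F$ in $O(\sqrt\theta k)$ vertices, so $|Y_1|<(1-\gamma)k$.

The set $N(v)\cap R\cap V_1\cap Y$ has $(1-o(1))\theta k$ vertices. Each of them has fewer than $2\theta k$ neighbours in $K$, and so has only $o(k)$ neighbours outside $F\cup Y_1$. Those $u$ among them with $|N(u)\triangle F|\le\gamma k/2$ lie in a single set $W(u_0)$, so there are at most $(1-\gamma+o(1))\theta k$ of them. The others form a set $N'$ of size $\Omega(\theta k)$. Each vertex of $N'$ has $\Omega(k)$ neighbours in $Y_1$ and, as $|Y_1|<(1-\gamma)k$, also $\Omega(k)$ neighbours in $F$.

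Fix $y\in Y_1$, and let $S$ be the set of vertices of $N(y)\cap R$ that are adjacent to at least half of $Y_1$. By the choice of $R$, each vertex of $Y_1$ misses only $O(\theta^{3/2}k)$ vertices of $N(y)\cap R$, and hence $S$ contains all but $O(\theta^{3/2}k)$ vertices of this set. So each vertex of $Y_1$ has at least $(1-\frac32\xi)\theta k$ neighbours in $S$, and each vertex of $N'$ has $\Omega(\theta k)$ neighbours in $S$. The sets $F$, $Y_1$ and $S$ are disjoint.

Embed the children of $z$ in $T^*$ into $N'$. If at most $(1-2\xi)\theta k$ vertices of $T^*$ have odd depth, continue greedily with even depths in $Y_1$ and odd depths in $S$. Otherwise only $o(\theta k)$ vertices have even depth, and we continue with even depths in $S$ and odd depths in $Y_1$.
\end{proof}

\subsection{Trees with few leaves}

\begin{lemma}\label{lem:narrow}
Fix $M\ge1$ and $0<\gamma\le\frac1{10}$. Suppose $T$ has $o(k)$ leaves, and $H$ is $T$-free with $\Delta(H)\le Mk$ and $d(H)\ge(1-o(1))k$. Then $H$ has a subgraph on $O(k)$ vertices with average degree at least $(1-3\gamma)k$.
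\end{lemma}

\begin{proof}
Put $s=\lceil20/\gamma\rceil+1$ and $\tau_i=(1-\gamma-i\gamma/s)k/2$. Suppose all subgraphs on at most $sMk$ vertices have average degree below $(1-3\gamma)k$. Root $T$ anywhere. Each level has $o(k)$ vertices, and we embed $T$ level by level in at most $s$ rounds.

Let $K_0\subseteq V(H)$ maximise $e(K_0)-\tau_0|K_0|$, and embed the root into $K_0$. At the start of round $i$, the last embedded level lies in $K_{i-1}$. We embed further levels greedily into $K_{i-1}$ until their image $F_i$ has between $\gamma k/20$ and $\gamma k/10$ vertices. Then we choose $K_i\subseteq K_{i-1}\sm F_i$ maximising $e(K_i)-\tau_i|K_i|$, and spend a bounded number of \emph{transit} levels to move into $K_i$. By maximality, every $U\subseteq K_i$ meets at least $\tau_i|U|$ edges of $H[K_i]$. As the transit levels have $o(k)$ vertices in total, the greedy steps are possible.

It remains to describe the transit. Let $Y=K_{i-1}\sm(K_i\cup F_i)$. This set meets at least $\tau_{i-1}|Y|$ edges of $H[K_{i-1}]$, and at most $\tau_i|Y|$ of these avoid $F_i$. So $\gamma k|Y|/2s\le Mk|F_i|$, and $U_0:=Y\cup F_i$ has at most $sMk$ vertices. Consequently, every $U\subseteq U_0$ sends at least $\gamma k|U|/2$ edges to $K_{i-1}\sm U$.

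Let $U_{j+1}$ consist of the vertices of $U_j$ with fewer than $\gamma k/4$ neighbours in $K_{i-1}\sm U_j$. If $U_{j+1}\ne\emptyset$, then one of its vertices has $\gamma k/2$ neighbours in $K_{i-1}\sm U_{j+1}$, so $|U_j\sm U_{j+1}|\ge\gamma k/4$. Thus $U_j=\emptyset$ for some $j=O(1)$. Each vertex of $U_j\sm U_{j+1}$ has at least $\gamma k/10$ unused neighbours in $K_{i-1}\sm U_j$, and we embed its children there. Once in $K_i$, we stay in $K_i$. After $O(1)$ levels we have left $U_0$, as required.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:stab}}

We may assume that $e^+(U)\ge(\frac12-o(1))k|U|$ for all $U$. Put $n=|H|$, so $\df(H)=o(kn)$.

Suppose first that there is a set $F$ of at most $k+1$ vertices such that, for some $d=o(k)$, the $d$-core of $H-F$ misses a set $Y$ of $\omega(k)$ vertices of $H-F$. Then $e(Y,F)\ge(\frac12-o(1))k|Y|$, so some $100k$ vertices of $Y$ have $(\frac12-o(1))k$ neighbours in $F$ each. Apply Lemma~\ref{lem:cover} to the graph induced by them and $F$. Some vertex $x$ has degree at least $40k$. By~\eqref{eq:heavy}, the set $P_x$ contains $2k$ of the chosen vertices, and $|S_x|\le\alpha k'$. Hence $a=(\frac12+o(1))k$, and we obtain a block of type III with $|P|=2k$.

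So we may assume there are constants $0<\theta<\frac1{10}$ and $M$ such that, whenever $|F|\le k+1$, the $3\theta k$-core of $H-F$ misses at most $Mk$ vertices of $H-F$. Let $L$ be the set of vertices of degree at least $(M+2)k$. Let $\mathcal E$ be the edge set of a pendant subtree with between $\theta k$ and $2\theta k$ edges, and root $T$ at a leaf outside it. A weak copy of $T$ with vertex set $F$ could be completed greedily in the $3\theta k$-core of $H-F$. Thus Lemma~\ref{lem:count} applies and gives
\[\theta k|L|+\frac{\theta k-\Delta}{(M+2)k}\,e(L,V(H)\sm L)=o(kn).\]
Also $e(L)\le k|L|$, since $H$ is $T$-free. So $H_1=H-L$ has $(1-o(1))n$ vertices, average degree $(1-o(1))k$ and maximum degree $O(k)$. By Lemma~\ref{lem:regular}, it suffices to find a subgraph of $H_1$ whose average and maximum degree are both $(1+o(1))k$.

If $T$ has $\Omega(k)$ leaves, apply Lemma~\ref{lem:count} to $H_1$. This time $\mathcal E$ consists of the edges at the leaves other than the root, and $L$ of the vertices of degree at least $k$. Weak copies can again be completed greedily, so $|L|=o(n)$, and $H_1-L$ is as desired.

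If $T$ has $o(k)$ leaves, fix a small $\gamma>0$ and take a subgraph $H_2$ given by Lemma~\ref{lem:narrow}. We may assume $\delta(H_2)\ge k/3$. By~\eqref{eq:heavy} and~\eqref{eq:charge}, the graph $H_2^*$ has $O(\gamma|H_2|)$ heavy vertices. Its other vertices induce in $H_2$ a graph of maximum degree at most $(1+o(1))k$ and average degree $(1-O(\gamma))k$, where the implicit constant depends only on $M$. Now let $\gamma\to0$ slowly.\qed

\section{The exact bound}\label{sec:main}

Suppose Theorem~\ref{thm:main} is false. For each tree $T$ of our sequence, let $G=(V,E)$ be a $T$-free graph with $e(G)>g(n)$ whose order $n$ is as small as possible. Then $n>k$. If $r$ is the remainder of $n$ modulo $k$, then $\df(G)<r(k-r)$. By minimality,
\begin{equation}\label{eq:min}
e^+(U)>g(n)-g(n-|U|)\ge g(|U|)\qquad\text{for all nonempty }U\subseteq V.
\end{equation}
Applying this to sets of $2d+1$ vertices, we see that for every integer $d<k/2$,
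\begin{equation}\label{eq:degen}
\parbox{0.8\textwidth}{a list of vertices in which each vertex has at most $d$ neighbours besides its predecessors has length at most $2d$.}
\end{equation}

\subsection{Embedding trees into blocks}

Given a block $(P,Q)$ of $G$, let $Z=V(T)$ in type I, let $Z=B$ in type II, and let $Z$ be either of $A$, $B$ in type III. Thus $|Q|=|Z|+o(k)$. The \emph{side} of a vertex of $T$ is $Q$ if the vertex lies in $Z$, and $P$ otherwise. Choose $\eta\to0$ so that $\Delta$ and all the error terms in the definition of the block are $o(\eta k)$. Put
\[\theta=\sqrt\eta\qquad\text{and}\qquad\eps=1/\log(1/\eta),\]
and let $(T^*,z^*)$ be a pendant subtree with between $\theta k$ and $2\theta k$ edges.

An embedding $\phi$ of a subtree $T_0\subseteq T$ into $G$ is \emph{admissible} if it uses at most $\eps k/4$ vertices of $P$, at least $k/20$ vertices of $Z$ have distance at least $2$ from $T_0$, and each vertex of $T_0$ with a neighbour outside $T_0$ is embedded into its side.

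\begin{lemma}\label{lem:extend}
Let $Q'$ arise from $Q$ by adding at most $\eta k$ vertices outside $P$, each with at least $\eps k/2$ neighbours in $P$. Let $m$ be the number of pairs of distinct non-adjacent vertices in $P\times Q'$, and set
\[\mu=\lfloor\eps m/k\rfloor\qquad\text{and}\qquad t=|Z|-1-|Q'|+\mu.\]
Then the \emph{gain} $|Z\cap V(T_0)|-|Q'\cap\phi(T_0)|$ of any admissible embedding $\phi$ is at most $t$. In particular, $t\ge0$.
\end{lemma}

\begin{proof}
Otherwise $|Q'\sm\phi(T_0)|\ge|Z\sm V(T_0)|+\mu$, and we extend $\phi$ to $T$. Root $T$ in $T_0$. Choose an independent set $X\subseteq Z$ of $\Omega(k)$ vertices that have distance at least $2$ from $T_0$ and degree at most an absolute constant $C$. These will be embedded last.

Reserve $\eps^2k$ unused vertices in each side. Let $\pi$ be a uniformly random injection that sends each vertex of $T-T_0-X$ to an unused, unreserved vertex of its side. Each side has $\Omega(k)$ vertices to spare. Going down the tree, embed $y$ into $\pi(y)$, unless its parent is outside $X$ and has an image not adjacent to $\pi(y)$. In that case call $y$ \emph{misplaced}, and embed it into a reserved neighbour of that image. Given the earlier steps, $y$ is misplaced with probability $O(\eta)$. So with probability $1-o(1)$, the reserved vertices suffice and at most $\theta k$ vertices of $X$ have a misplaced neighbour.

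Let $w\in Q'$ lie in $m_w$ of the pairs counted by $m$ as second entry. Let $Y_w$ count the $x\in X$ with $\pi(N_T(x))\subseteq N(w)\cup\{w\}$. Then $\mathbb EY_w=\Omega(\eps^Ck)$. Each $x$ fails to be counted with probability $O(m_w/k)$. The events for two vertices with disjoint neighbourhoods have non-positive covariance, and only $O(\Delta k)$ pairs have intersecting neighbourhoods. So $Y_w$ has variance $O(m_w\Delta)$. Call $w$ \emph{bad} if $Y_w<\mathbb EY_w/2$. By Chebyshev's inequality, the expected number of bad vertices is $O(\eta\eps^{-2C}m/k)=o(\eps m/k)$. Hence we may fix an outcome as above with at most $\mu$ bad vertices.

We can now choose $|X|$ unused vertices of $Q'$ that are not bad. Each $x\in X$ can be embedded into all but $O(\eta k)$ of them, and each of them can receive $\Omega(\eps^Ck)$ of the vertices of $X$. Hall's theorem completes the embedding.
\end{proof}

Let $Q^+$ be the set of all vertices with at least $\eps k$ neighbours in $P$. Then
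\begin{equation}\label{eq:plus}
|Q^+\sm Q|<\eta k.
\end{equation}
Indeed, otherwise we could add $\eta k$ of these vertices to $Q$, deleting them from $P$ if necessary. This would give $m=O(\eta k^2)$ and $t<0$.

In types II and III, we can ensure that $P\cap Q^+=\emptyset$ by deleting at most $\eta k$ vertices from $P$. From now on $m$, $\mu$, $t$ and gains refer to $Q'=Q^+$, so $0\le t=O(\eta k)$. In type III the two choices of $Z$ give two values $t_A\le t_B$, and we set $t=t_B$.

\begin{lemma}\label{lem:stray}
In type I, let $W=P$. In types II and III, assume $P\cap Q^+=\emptyset$, and let $W$ be a set of $O(k)$ vertices outside $Q^+$, each adjacent to all but $o(k)$ vertices of $Q$. Let $\Gamma$ be a set of edges from $W$ to $V\sm Q^+$ with maximum degree $o(k)$. Then $|\Gamma|=o(tk)$, where for $t=0$ this means that $\Gamma=\emptyset$.
\end{lemma}

\begin{proof}
For each edge of $\Gamma$, fix an end in $W$ and call it the \emph{tail}. Assuming the lemma fails, we embed $T^*$ with gain more than $t$ and with $z^*$ in its side. This contradicts Lemma~\ref{lem:extend}. Unless stated otherwise, vertices go greedily into their sides. In type II, all but $2a+1$ vertices of $T^*$ are leaves of $T$ in $Z$. In type III, we may choose $Z$ to contain any given leaves from one colour class.

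If $t=0$, take a leaf of $T^*$ in $Z$ at depth at least $2$. Embed its edge onto an edge of $\Gamma$, with the parent at the tail, and extend greedily. This gives gain $1$. So let $t\ge1$ and $|\Gamma|=\Omega(tk)$. By Lemma~\ref{lem:trees}(iv) there are two cases.

\medskip\noindent\textbf{Case 1:} $T^*$ has $\Omega(\theta k)$ leaves.

Select $\Omega(\theta k)$ leaves in $Z$, all in one colour class and at depth at least $2$. Call $v\in P\cup Q$ \emph{tame} if it meets at most $20|\Gamma|/k$ edges of $\Gamma$ and, in case $v\in Q$, is adjacent to the tails of at least $3|\Gamma|/4$ edges. By averaging, at most $k/10+o(k)$ vertices of $P\cup Q$ are not tame.

We embed $T^*$ downwards from $z^*$ into tame vertices, with the following exception. Suppose we reach a parent $p$ of $\ell_p\ge1$ selected leaves while the gain is at most $t$. The tame vertices used so far meet $O(\theta|\Gamma|)$ edges of $\Gamma$, and the $O(t)$ other used vertices meet $o(tk)$ edges. So at least $|\Gamma|/2$ edges have unused ends and a tail adjacent to the image of the parent of $p$. Some vertex $u$ is the tail of $\Omega(t)$ of them. Embed $p$ into $u$, and send as many of its selected leaves as possible along these edges, stopping if the gain reaches $t+1$. This does happen, because
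\[\textstyle\sum_p\min\{\ell_p,\Omega(t)\}=\Omega(\theta k)\min\{1,t/\Delta\}>t.\]

\noindent\textbf{Case 2:} The type is I or III, and $T^*-z^*$ contains $t+1$ disjoint bare paths of $T$ of length $20$.

An \emph{ear} is a path in $G$ with ends in $Q$ and inner vertices outside $Q^+$, whose length is $2$ in type I, and $3$ or $4$ in type III. Using common neighbours in the block, we can route a bare path through one or two prescribed ears while keeping its ends in their sides. We gain $1$ from an ear of length $2$ or $4$, or from two ears of length $3$ joined through a vertex of $P$. So we may assume that a maximal family of disjoint ears has fewer than $2t+2$ members. Its vertex set $D$ meets only $o(tk)$ edges of $\Gamma$.

Let $Y$ be the set of vertices outside $Q^+\cup D$ with at least two neighbours in $Q\sm D$, and let $R=V\sm(Q^+\cup D\cup Y)$. In type I, we have $Y=\emptyset$. In type III, the set $Y$ is independent and contains $(W\cup P)\sm D$, and no vertex of $R$ has two neighbours in $Y$. In both types, the edges of $\Gamma$ avoiding $D$ have distinct ends in $R$, and each vertex of $R$ has $o(k)$ neighbours outside $R$.

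By~\eqref{eq:degen}, the $3\theta k$-core $K$ of $G[R]$ misses only $o(k)$ vertices of $R$. Hence $\Omega(tk)$ edges of $\Gamma$ go from $W\sm D$ to $K$, and $t+1$ of them form a matching. Embed $T^*$ downwards, reserving this matching. Whenever we reach one of the bare paths outside $K$, we route it through a new matching edge into $K$ and embed everything below in $K$. Each bare path then has a vertex of $Z$ outside $Q^+$, so the gain exceeds $t$.
\end{proof}

In types I and II the roles of $P$ and $Q$ are symmetric, and we define $P^+$ accordingly.

\begin{lemma}\label{lem:isolate}
In type I or II, let $w$ have at least $2\Delta$ neighbours in $P$. Then $w$ has fewer than $2\Delta$ neighbours in the $3\theta k$-core of $G-(P\cup Q)$, and in type II also fewer than $2\Delta$ neighbours in $Q$. In total, $w$ has $O(\eps k)$ neighbours outside $P$.
\end{lemma}

\begin{proof}
If one of the first two claims fails, embed $z^*$ into $w$. Embed its branches outside $T^*$ greedily into the block, starting in $P$. Embed its branches in $T^*$ into the core, or into the block starting in $Q$, respectively. Neither side receives more than $(1-\theta/2)k$ vertices, so this embeds $T$. Finally, by~\eqref{eq:degen} and~\eqref{eq:plus}, only $O(\eps k)$ vertices lie outside the block and the core.
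\end{proof}

In particular, $P^+\cap Q^+=\emptyset$ in type II. Now enlarge a block of type I or II by adding to each side all vertices that miss at most $\sqrt\eps k$ vertices of the other side. By~\eqref{eq:plus} this is again a block, for which we choose a new, larger $\eta$. Lemma~\ref{lem:isolate}, applied to the old block, shows that the new block is \emph{saturated} in the following sense. A vertex of $Q^+\sm Q$ that misses $x$ vertices of $P$ has $o(x)$ neighbours outside $P$, and likewise with $P$ and $Q$ exchanged.

\subsection{Almost split graphs}

\begin{proposition}\label{prop:III}
$G$ has no block of type III with $|P|\ge3k/2$. If $n=(\frac32+o(1))k$, then $G$ has no block of type III at all.
\end{proposition}

\begin{proof}
Take such a block with $P\cap Q^+=\emptyset$. Adding the definitions of $t_A$ and $t=t_B$ gives
\begin{equation}\label{eq:j}
j:=k-1-2|Q^+|=t_A+t-2\mu.
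\end{equation}

Suppose first that $|P|\ge(\frac32-o(1))k$. Choose $\theta k$ edges to $V\sm Q^+$ at each vertex of $P$ that has this many. Lemma~\ref{lem:stray} shows that there are only $o(k)$ such vertices. Shrink $P$ to exactly $k$ of its other vertices, and redefine $Q^+$, $m$ and $t$ accordingly. Now Lemma~\ref{lem:stray} applies to all edges from $P$ to $V\sm Q^+$. So by~\eqref{eq:j},
\[e^+(P)\le k|Q^+|-m+o(tk)\le\binom k2-\frac{tk}2+\eps m-m+o(tk)\le\binom k2,\]
contradicting~\eqref{eq:min}.

Now let $n=(\frac32+o(1))k$. Here $g=f$ by Fact~\ref{fact:g}, so~\eqref{eq:min} gives $\delta(G)\ge r=(\frac12+o(1))k$. Each vertex of $W=V\sm Q^+$ has $o(k)$ neighbours in $W$, and is thus adjacent to all but $o(k)$ vertices of $Q$. By Lemma~\ref{lem:stray}, $e(W)=o(tk)$. With $s=|Q^+|$ we obtain
\begin{align*}
\df(G)&\ge s(k-s)+j|W|+2m-2e(W)\\
&=\frac{k^2-1}4+j\Big(|W|-\frac{j+2}4\Big)+2m-o(tk).
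\end{align*}
The bracket is $(1+o(1))k$, so~\eqref{eq:j} gives $\df(G)\ge(k^2-1)/4$. As $\df(G)$ is an integer, it is at least $\lfloor k^2/4\rfloor\ge r(k-r)$, a contradiction.
\end{proof}

\subsection{Almost complete bipartite graphs}

\begin{proposition}\label{prop:II}
$G$ has no block of type II.
\end{proposition}

\begin{proof}
Take a saturated block, and put $U=P^+\cup Q^+$, $p=|P^+|$ and $q=|Q^+|$. In this proof let $m$ count all non-edges between $P^+$ and $Q^+$, and let $\mu=\lfloor\eps m/k\rfloor$. Put $t_P=b-1-p+\mu$, $t_Q=b-1-q+\mu$ and $t=t_P+t_Q$. Lemmas~\ref{lem:extend} and~\ref{lem:stray} remain valid for $(P,Q)$ with $t_Q$, and for $(Q,P)$ with $t_P$.

Let $H$ be the $0.6k$-core of $G-U$. Let $J$ consist of the first $t$ vertices deleted in forming $H$, or of all of them if there are fewer. Let $\Gamma$ be the set of edges that lie inside $P$, lie inside $Q$, or join $P\cup Q$ to $V\sm(U\cup J)$. By Lemmas~\ref{lem:stray} and~\ref{lem:isolate}, $|\Gamma|=o(tk)$. As the block is saturated,
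\begin{equation}\label{eq:UJ}
e^+(U\cup J)\le pq-m+o(m)+0.7k|J|+|\Gamma|.
\end{equation}
We can add $|J|\le t$ vertices to the sides of $K_{p-\mu,q-\mu}$ and keep it basic, so $g(|U\cup J|)\ge pq-3\eps m+0.9k|J|$. Thus~\eqref{eq:min} gives $|\Gamma|>m/2+0.2k|J|$. Hence $\Gamma\ne\emptyset$ and $t\ge1$, and $\mu$ and $|J|$ are $o(t)$. In particular, $V\sm(U\cup J)=V(H)$.

Let $y_P$ and $y_Q$ be the largest degrees in $\Gamma$ of a vertex of $P$ and of $Q$. Let $u$ be a vertex attaining one of them, say $y\ge1$. Embed a centroid $z$ into $u$, ordering the two sides so that $u$ lies in the side of $z$. Let $t'\in\{t_P,t_Q\}$ be the corresponding parameter. We can send a branch at $z$ along an edge of $\Gamma$, and embed it either into $H$ or into the block with the sides reversed. If the branch has $a'$ vertices in $A$ and $b'$ in $B$, this gains at least its \emph{weight} $b'-a'$.

No branch has more than $\theta k$ vertices, as otherwise we could send it away and finish greedily. At most $a$ branches have two or more vertices, and their weights sum to $(1-o(1))k$. Send up to $y$ of them away, heaviest first, stopping if the total weight exceeds $t'$. This embedding is admissible, so by Lemma~\ref{lem:extend} the total weight is at most $t'$. Hence $at'\ge(1-o(1))yk$. The two choices of $u$ use different members of $\{t_P,t_Q\}$. So with $Y=y_P+y_Q\ge1$,
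\[at\ge(1-o(1))Yk\qquad\text{and}\qquad a\max\{t_P,t_Q\}\ge(1-o(1))k.\]

Since $k-p=a+t_P-\mu$ and $k-q=a+t_Q-\mu$, we have $k\le|U|\le|U\cup J|\le2k$. A direct calculation gives
\[f(|U|)-pq\ge\frac{(k-p)^2+(k-q)^2}2-k=(1-o(1))\Big(a^2+at+\frac{t_P^2+t_Q^2}2\Big)-k.\]
The bracket is at least $2at$, and also at least $(1+\sqrt2)a\max\{t_P,t_Q\}$. Using the first bound if $Y\ge2$ and the second if $Y=1$, we get $f(|U|)-pq\ge1.4Yk\ge|\Gamma|$. Moreover, $f(|U\cup J|)\ge f(|U|)+0.9k|J|$. So~\eqref{eq:UJ} yields $e^+(U\cup J)\le f(|U\cup J|)$, contradicting~\eqref{eq:min}.
\end{proof}

\subsection{Almost complete graphs}

\begin{proposition}\label{prop:I}
$G$ has no block of type I.
\end{proposition}

\begin{proof}
Take a saturated block, and put $U=Q^+$ and $\tau=k-|U|=t-\mu$. At least $m/2$ edges are missing inside $U$, and $\binom{|U|}2\le g(|U|)+2\eps m$ because $|U|\le k+\mu$. Only $o(m)$ edges join $U\sm Q$ to $V\sm U$. So~\eqref{eq:min} gives $e(Q,V\sm U)>m/3$, while $e(Q,V\sm U)=o(tk)$ by Lemmas~\ref{lem:stray} and~\ref{lem:isolate}. Therefore
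\begin{equation}\label{eq:tau}
1\le\tau=(1-o(1))t\qquad\text{and}\qquad e(U,V\sm U)=o(\tau k).
\end{equation}

Choose $X\subseteq V\sm U$ of size $\tau$ with $e^+(X)$ as small as possible, and write $e^+(X)=\tau(k-\tau)+\binom\tau2-\gamma$. Let $H=G-(U\cup X)$, which is nonempty, and let $\Gamma$ be the set of edges between $Q$ and $H$. We have $e^+(U\cup X)\le\binom k2-\gamma+|\Gamma|$, so~\eqref{eq:min} gives
\begin{equation}\label{eq:gamma}
\gamma<|\Gamma|=o(\tau k).
\end{equation}
Some vertex of $X$ has at least $k-\tau-\gamma/\tau$ neighbours outside $X$. Exchanging it with a vertex of $H$ cannot decrease $e^+(X)$. So, if $D=o(k)$ is the largest number of neighbours in $U$ of a vertex of $H$, then
\[\delta(H)\ge k-\sigma\ge(1-o(1))k,\qquad\text{where }\sigma=\tau+\gamma/\tau+1+D.\]

By Propositions~\ref{prop:stab},~\ref{prop:III} and~\ref{prop:II}, the graph $H$ contains a second block of type I. Saturating it, we get $U'$ and $\tau'$ to which all of the above applies, with $|U\cap U'|=o(k)$. Exchanging the blocks if necessary, assume $\tau\le\tau'$. By~\eqref{eq:tau}, almost all vertices of $U'$ have degree at most $k-1-(1-o(1))\tau$. Comparing $X$ with $\tau$ of them gives
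\begin{equation}\label{eq:half}
\gamma\ge(\tfrac12-o(1))t^2.
\end{equation}

Next we bound the degrees in $\Gamma$. Let $z$ be a centroid, and let $h\le\Delta$ be the number of its \emph{proper} branches, those with at least two vertices. Together they have at least $k-\Delta$ vertices. Let $u\in Q$ have the largest number $y\ge1$ of neighbours in $H$. Embed $z$ into $u$, and send up to $y$ branches into $H$, largest first, stopping if their total order exceeds $t$. This embedding is admissible, so by Lemma~\ref{lem:extend} the $y$ largest branches have at most $t$ vertices in total. Hence
\begin{equation}\label{eq:y}
y(k-\Delta)/h\le t.
\end{equation}
It follows that $h\to\infty$, $y=o(h)$, $y=o(t)$ and $\gamma<|\Gamma|\le y|Q|=O(t\Delta)$. Also $D=O(\eta k)$ by Lemma~\ref{lem:isolate} and~\eqref{eq:plus}, so $\sigma=O(\eta k)$.

The $D$ largest branches have fewer than $\sigma$ vertices in total. Otherwise, embed $z$ into a vertex of $H$ with $D$ neighbours in $U$, and send branches into $U$, largest first, until their total order reaches $\sigma$. This is possible, as we send either one branch or at most $2\sigma$ vertices. The rest of $T$ then embeds greedily into $H$. So $D\le\sigma\Delta/k=o(\sigma)$, and~\eqref{eq:half} shows that $\Gamma$ has maximum degree $o(\gamma/t)$. By~\eqref{eq:gamma}, any half of $\Gamma$ contains a matching of size $\omega(t)$.

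Suppose $z$ is embedded into $v\in Q$, and the ends in $Q$ of such a matching are adjacent to $v$. Then a proper branch can gain at least $1$ from a matching edge. We embed its root into the end in $Q$, and one child of the root, with all its descendants, into $H$. If $h>10t$, choose $v$ by averaging and do this for the $t+1$ smallest proper branches. This contradicts Lemma~\ref{lem:extend}.

So $h\le10t$. By~\eqref{eq:y}, only $o(yk)=o(t^2)$ edges of $\Gamma$ have their end in $Q$ outside $N(u)$, and we may take $v=u$. Send the $y$ largest branches into $H$, and use matching edges for the $\lfloor0.9(h-y)\rfloor$ smallest proper branches. At least $(0.1-o(1))k$ vertices lie in untouched branches, so the embedding fits into $H$ and is admissible. By Lemma~\ref{lem:extend},
\[t\ge(1-o(1))(yk/h+0.9h)\ge(2-o(1))\sqrt{0.9yk}.\]
Thus $|\Gamma|\le y|Q|\le(1+o(1))t^2/3.6$, contradicting~\eqref{eq:gamma} and~\eqref{eq:half}.
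\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

By Propositions~\ref{prop:stab},~\ref{prop:III},~\ref{prop:II} and~\ref{prop:I},
\begin{equation}\label{eq:nodense}
\text{no subgraph of $G$ has average degree at least }(1-o(1))k.
\end{equation}
Since $\df(G)<r(k-r)$, it follows that $n=O(k)$ and that $r$ and $k-r$ are $\Omega(k)$. By~\eqref{eq:min} and Fact~\ref{fact:g}, every set $U$ of at most $r$ vertices has $e^+(U)\ge r|U|-|U|^2/2-O(k)$. So all but $o(k)$ vertices have degree at least $r-o(k)$. Delete the exceptions, and apply Lemma~\ref{lem:cover} to obtain $G^*$.

From now on we work in $G^*$. We measure numbers of vertices, including $n$, $r$ and degrees, in units of $k'$, and numbers of edges and total charges in units of $k'^2$. The symbols $\approx$, $\lesssim$ and $\gtrsim$ allow errors $o(1)$. Let $D$ be the total charge in~\eqref{eq:charge}. Then
\begin{equation}\label{eq:basic}
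n\gtrsim1+r,\qquad\delta(G^*)\gtrsim r,\qquad D\lesssim r(1-r).
\end{equation}
By~\eqref{eq:min},
\begin{equation}\label{eq:sets}
2e^+(U)\gtrsim1+(|U|-1)^2\qquad\text{whenever }1\lesssim|U|\lesssim2.
\end{equation}
Moreover,~\eqref{eq:min} and~\eqref{eq:nodense} imply that
\begin{equation}\label{eq:closed}
\text{every set $U$ with $|U|\approx1$ or $|U|\approx2$ sends $\Omega(1)$ edges to its complement.}
\end{equation}
Let $d$ be the maximum degree of $G^*$.

\medskip\noindent\textbf{Case 1:} $d\ge1+\Omega(1)$.

Let $L$ and $\Lambda$ be the sets of heavy and of light vertices. Choose $x_0\in L$ minimising $s=|S_{x_0}|$. By~\eqref{eq:heavy}, we have $r\lesssim s\le\frac12$ and $|\Lambda|\ge s+\Omega(1)$, and there is $P_0\subseteq P_{x_0}$ with $|P_0|=s$. By~\eqref{eq:charge}, the total charge of $L\cup P_0$ is at least
\[s|L|+s\big(1-s-\min\{s,|L|\}\big)=s(1-s)+s\max\{0,|L|-s\}.\]
So~\eqref{eq:basic} forces $s\approx r$, $|L|\lesssim r$ and $D\approx r(1-r)$, and the vertices outside $L\cup P_0$ have total charge $o(1)$. The value of $D$ shows that $G$ and $G^*$ differ in only $o(1)$ edges.

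Almost every $v\in\Lambda\sm P_0$ has $\deg(v)+\deg(v,L)\approx1$. Hence $r\approx s\approx|L|\approx\frac12$, and $\alpha\approx\frac12$ by~\eqref{eq:heavy}. Now $L$ alone carries almost all the charge, so almost every light vertex has neighbourhood $L$ up to $o(1)$ vertices. For each $x\in L$ it follows that $|S_x\triangle L|=o(1)$, and Lemma~\ref{lem:cover}(i) shows that $x$ has $o(1)$ neighbours outside $\Lambda\cup L$.

Thus only $o(1)$ edges leave $\Lambda\cup L$, and almost all other vertices have degree $1-o(1)$. By~\eqref{eq:nodense}, there are only $o(1)$ other vertices. So $n\approx\frac12+|\Lambda|$, and $|\Lambda|$ tends to a positive integer. Therefore $G$ has a block of type III, and either $n\approx\frac32$ or we can take $|P|\approx2$. This contradicts Proposition~\ref{prop:III}.

\medskip\noindent\textbf{Case 2:} $d\lesssim1$.

Put $\tau=1-d$. Since $D\gtrsim\tau n$, we have $\tau\lesssim\frac14$. Let $x$ be any vertex with $\deg(x)\approx d$, and let $N=N(x)$. Take a partition as in Lemma~\ref{lem:cover}(ii) minimising $|R|+|S\cap N|/\alpha+|S\sm N|/\beta$. Write $i$, $\rho$, $s$ for the sizes of $I\cap N$, $R\cap N$, $S\cap N$, and $\rho'$, $s'$ for those of $R\sm N$, $S\sm N$. Let
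\[Y=S\cup(R\sm N),\qquad y=|Y|=s+s'+\rho',\qquad U=N\cup Y.\]
By minimality, every vertex of $Y\sm N$ has a neighbour in $N$. Also $\rho'\le\beta\rho/\alpha$, since we could move $R\cap N$ to $S$ and $R\sm N$ to $I$. Every edge meeting $U$ either meets $Y$ or lies in $R\cap N$. So, with $\kappa=\beta s/\alpha+\alpha s'/\beta\ge s$,
\begin{equation}\label{eq:local}
i+\rho+s\approx d,\qquad\rho+y+\kappa\le1,\qquad|U|\approx d-s+y,\qquad2e^+(U)\le\rho^2+2dy.
\end{equation}
Using $1-y\ge\rho+\kappa$, then $\kappa^2\ge s^2+2ss'+(\alpha s'/\beta)^2$ and $\kappa\rho\ge s\rho'$, we find
\begin{align*}
1+(y-s-\tau)^2-\rho^2-2dy&=(1-y)^2-\rho^2+(s+\tau)^2-2ys\\
&\ge\kappa^2+2\kappa\rho+(s+\tau)^2-2ys\ \ge\ 2s\tau+\tau^2+(\alpha s'/\beta)^2.
\end{align*}
By~\eqref{eq:sets} and~\eqref{eq:local}, we conclude that
\begin{equation}\label{eq:big}
\text{if }|U|\ge1\text{, then }\tau\approx0\text{ and }\alpha s'\approx0.
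\end{equation}

\noindent\textbf{Case 2a:} $\tau=\Omega(1)$.

The vertices of $N\sm S$ have degree at most $\rho+y\le1-s$, so
\[D\gtrsim(d-s)s+\tau(n-d+s)\gtrsim s(1-s)+\tau^2.\]
If $d/2\lesssim s\le\frac12$, this exceeds $\frac14$ by $\Omega(1)$. So $d-2s=\Omega(1)$. By~\eqref{eq:big}, we can extend $U$ to a set $U'$ of size $1$ by adding vertices chosen uniformly at random. Bounding the degrees in $U'\sm(N\sm S)$ by $d$ gives
\begin{equation}\label{eq:small}
1\lesssim2e^+(U')\lesssim\rho^2+2d(\tau+s).
\end{equation}
As $\rho\lesssim d-s$, the right side is at most $1-\tau^2+s^2+o(1)$. As $\rho\le1-2s$, it is also at most $1-2(s-\tau)(d-2s)$. Hence $s\approx\tau$ and $\rho\approx1-2\tau$, so $y\approx\tau$ and $|U|\approx1-\tau$, and~\eqref{eq:small} is tight. Tightness means that almost all vertices outside $U$ have degree $d-o(1)$ and that they span $o(1)$ edges. But their neighbours in $U$ lie in $Y$, and $y\approx\tau\lesssim\frac14$ while $d\gtrsim\frac34$. This is a contradiction.

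\medskip\noindent\textbf{Case 2b:} $\tau\approx0$.

Now~\eqref{eq:local} gives $i\gtrsim y$. Thus $i=\Omega(1)$, as otherwise $U$ would violate~\eqref{eq:closed}.

We claim that $|S|\lesssim\frac12$. If not, then $s'=\Omega(1)$ because $s\le\alpha$. So $|U|>1$, and~\eqref{eq:big} gives $s\le\alpha=o(1)$. By~\eqref{eq:sets} and~\eqref{eq:local},
\[(1-y)^2+2y\lesssim2e^+(U)\lesssim\rho^2+2y.\]
So $\rho\approx1-y$, the set $R\cap N$ is almost complete, and almost all vertices of $Y$ have degree $1-o(1)$. Lemma~\ref{lem:cover}(iii), applied to the vertices of $N$, shows that any vertex with a neighbour in $N$ has only $o(1)$ neighbours outside $N$. Hence $Y$ is almost completely joined to $N$. If $\rho=\Omega(1)$, then most vertices of $R\cap N$ have a neighbour in $N$ and $\Omega(1)$ neighbours in $Y\sm N$, which is impossible. So $y\approx1$, and $U$ violates~\eqref{eq:closed}. This proves the claim.

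All neighbours of $I\cap N$ lie in $S$. We have therefore shown that
\begin{equation}\label{eq:last}
\text{every vertex of degree $1-o(1)$ has $\Omega(1)$ neighbours of degree at most $\tfrac12+o(1)$.}
\end{equation}
Furthermore, $r\lesssim|S|\lesssim\frac12$ and $i\gtrsim|S|$. So the initial charges of $I\cap N$ already sum to at least $i(1-|S|)\gtrsim r(1-r)$. By~\eqref{eq:basic}, we get $i\approx|S|\approx r$, and almost all vertices outside $I\cap N$ have degree $1-o(1)$. As $n\gtrsim1+r$, one of these lies outside $S$. It has no neighbour in $I\cap N$, which contradicts~\eqref{eq:last}. This completes the proof of Theorem~\ref{thm:main}.\qed

\end{document}
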